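\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newenvironment{pf}{\par\noindent{\it Proof.}}{\hfill$\square$\par\medskip}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}

\title{\bf On a Givental Type Representation of Hecke Operators
and the Compactness Conjecture in Genus Zero}
\author{Claude}
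\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove the compactness conjecture of Etingof, Frenkel and Kazhdan for
$PGL_n$-bundles on $\PP^1$ with at least three parabolic points, for all $n$
and over every local field. In particular the Hecke operators have discrete
joint spectrum with finite multiplicities. We write each fundamental Hecke
operator as an integral of unitary operators over a Grassmannian, and show in
Givental variables that the measure is finite. In characteristic zero we also
prove that the Hecke operators are compact for the adjoint groups of types
$B_l$, $C_l$, $D_{2l}$, $E_7$, $E_8$, $F_4$ and $G_2$.
\end{abstract}

\section{Introduction}

In 2021 P.~Etingof, E.~Frenkel and D.~Kazhdan formulated an analytic Langlands
correspondence for a curve $X$ over a local field $F$ \cite{EFK1} (see also
\cite{BK1}, \cite{Kon}, \cite{Te}). Let $\Bun$ be the stack of $G$-bundles on
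$X$ with Borel reductions at finitely many marked points, and let $\cH$ be the
Hilbert space of half-densities on its $F$-points. A dominant coweight
$\lambda$ and an unmarked point $x\in X(F)$ give the Hecke operator
\begin{equation}\label{hecke0}
(H_{\lambda,x}f)(E)=\int_{\Gr^\lambda(F)}f(E'),
\end{equation}
where $E'$ runs over the modifications of $E$ of type $\lambda$ at $x$. It is
not clear from the definition that this operator is bounded. The spectral side
of the correspondence rests on the {\it compactness conjecture} of \cite{EFK1},
which consists of two assertions:
\begin{itemize}
\item[(a)] the $H_{\lambda,x}$, $\lambda\neq0$, extend to commuting compact
normal operators on $\cH$, and $H_{\lambda,x}^*=H_{\lambda^*,x}$, where
$\lambda^*=-w_0\lambda$;
\item[(b)] the common kernel of these operators is zero.
\end{itemize}

There are two main lines of work on this problem. One studies Schwartz
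half-densities on the stack $\Bun$, on which the Hecke operators act naturally,
and tries to compare them with $\cH$ (see the survey \cite{BK2}). The other
uses explicit formulas. In this way the conjecture was proved in \cite{EFK2}
for $G=PGL_2$ and $X=\PP^1$. There the Hecke operator is an average of unitary
operators against a multiple of the measure $|s(s-1)(s-x)|^{-1/2}|ds|$, and a
high convolution power of the resulting measure on a product of copies of
$PGL_2(F)$ is absolutely continuous. Further rank one examples, and the analogy
with Baxter $Q$-operators, are discussed in \cite{EFK3}. We know of no earlier
proof of the conjecture for a simple group of rank greater than one.

To reach higher rank we use an idea of A.~Gerasimov, S.~Kharchev, D.~Lebedev
and S.~Oblezin \cite{GKLO}. They derived Givental's integral for the Toda wave
function \cite{Gi} by factoring a matrix into two-diagonal blocks, and related
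these blocks to the Baxter operator. In their variables the corner minors are
monomials, the natural measure is a Haar measure on a torus, and the ratios of
neighbouring minors form the potential which makes the integral converge.

We show that the same mechanism controls the Hecke operators of $PGL_n$. A
modification of type $\omega_k$ is a periodic difference operator $C_S$ with a
prescribed $k$-dimensional kernel $S$, and
\begin{equation}\label{main}
H_{\omega_k,x}f=c_k(x)\int_{\Gr(k,n)(F)}g_S^*f\;
\frac{|dS|}{|\Theta(S)\,\Theta(\nabla S)|^{1/2}}\,.
\end{equation}
Here $g_S^*$ is the unitary action of $C_S$ on half-densities, $\Theta$ is the
product of the $n$ cyclically consecutive minors, and $\nabla$ is a cyclic
two-diagonal matrix. In Givental variables $|dS|/|\Theta(S)|$ is a Haar
measure, and $\Theta(\nabla S)/\Theta(S)$ plays the role of the potential. This
leads to our main result.

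\begin{te}\label{T1}
Let $F$ be any local field and $n\geq2$. Assertions {\rm(a)} and {\rm(b)} hold
for $G=PGL_n$ and $X=\PP^1$ with at least three marked points in $\PP^1(F)$.
Hence $\cH$ is the Hilbert direct sum of finite-dimensional joint eigenspaces
of the Hecke operators.
\end{te}

With Bott--Samelson varieties in place of explicit coordinates, the argument
gives the first assertion for most of the other types.

\begin{te}\label{T2}
Let $F$ have characteristic zero, and let $G$ be a split simple adjoint group
whose Weyl group contains $-1$. Then {\rm(a)} holds for $X=\PP^1$ with at least
three marked points in $\PP^1(F)$.
\end{te}

The passage from a finite average of unitary operators to compactness is taken
from \cite{EFK2}, as is the idea of proving (b) by letting $x$ approach a
marked point. What has to be done in higher rank is to construct the average,
to prove that its mass is finite, and to show that its iterates are absolutely
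continuous. For the construction we forget part of the parabolic structure, so
that the generic bundle becomes rigid. The rigid moduli problems we use are
known from \cite{KY} and \cite{Yu}. The appearance of Givental type potentials
in Hecke correspondences of a rigid (wildly ramified) moduli problem was found
in \cite{LT}.

Section 2 defines the Hecke operators and describes the modifications by
difference operators. Formula (\ref{main}) and its convergence are established
in Section 3. Section 4 completes the proof of Theorem \ref{T1}, and Section 5
proves Theorem \ref{T2}. The cases left open are listed in Section 6. Two
technical proofs are placed in Appendices A and B.

\section{Hecke operators and difference operators}

Throughout, $X=\PP^1$ has coordinate $t$, and the marked points are
$0,\infty,t_1,\ldots,t_m$, where $m\geq1$ and $t_1=1$. The point $x\in F$ is
unmarked, and $\tau=t-x$. We write $|\cdot|$ for the modulus of $F$ (for
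$F=\CC$, the square of the usual absolute value) and $d^\times u=|du|/|u|$. The
canonical bundle is denoted by $K$.

For a smooth variety $Y$ over $F$, let $L^2(Y)$ be the space of square
integrable half-densities on $Y(F)$. It does not change when $Y$ is replaced by
a dense open subset. So $\cH$ can be computed on any dense open substack of
$\Bun$ which is a variety.

\subsection{Definition of the Hecke operators}

Let $Z=Z_\lambda$ be the stack of modifications $E\dashrightarrow E'$ at $x$ of
type exactly $\lambda$. The flags of $E$ and $E'$ are identified by the
modification. The maps $p,p':Z\to\Bun$ which remember $E$ and $E'$ are smooth,
and their fibres are the orbits $\Gr^\lambda$ and $\Gr^{\lambda^*}$ in the
affine Grassmannian. If $\fg_E$ is the lattice of sections of $\ad E$ over the
formal disc at $x$, the tangent spaces to the fibres are
\[
\cT_p=\fg_E/(\fg_E\cap\fg_{E'}),\qquad
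\cT_{p'}=\fg_{E'}/(\fg_E\cap\fg_{E'}).
\]
They are dual under the pairing
\begin{equation}\label{pair}
\langle\xi,\xi'\rangle=\Res_x(\xi,\xi')\,dt,
\end{equation}
where $(\,,)$ is the Killing form. For $PGL_n$ we regard $E$ as a vector bundle
up to twist by a line bundle, and use $\operatorname{End}E$ with the trace form
instead. This works in all characteristics.

Write an element of $\det\cT Z$ in two ways, as
$\eta\wedge\sigma=\eta'\wedge\sigma'$, with $\sigma\in\det\cT_p$,
$\sigma'\in\det\cT_{p'}$, $\eta\in\det\cT_E\Bun$ and
$\eta'\in\det\cT_{E'}\Bun$. For half-densities $f,h$ on $\Bun$ the integrand in
\begin{equation}\label{def}
(H_{\lambda,x}f,h)=\int_{Z(F)}f(\eta')\,\overline{h(\eta)}\,
|\langle\sigma,\sigma'\rangle|^{1/2}
\end{equation}
is a well-defined density. This is the meaning of (\ref{hecke0}).

In other words, (\ref{pair}) gives an isomorphism
$K_Z^2\simeq p^*K_{\Bun}\otimes p'^*K_{\Bun}$. In \cite{EFK1} such an
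isomorphism is taken from \cite{BD}. The two agree up to a constant, because
both are local at $x$ and regular functions on $\Gr^\lambda$ and on $\Bun$ are
locally constant.

The following formal properties are known (cf.\ \cite{BD}, \cite{EFK1}).

\begin{lem}\label{formal}
On non-negative half-densities, with the value $+\infty$ allowed,
$H_{\lambda^*,x}$ is the transpose of $H_{\lambda,x}$, and
\[
H_{\lambda,x}H_{\mu,x}=H_{\lambda+\mu,x},\qquad
H_{\lambda,x}H_{\mu,y}=H_{\mu,y}H_{\lambda,x}.
\]
\end{lem}

\begin{pf}
The first claim is the symmetry of (\ref{def}). By Tonelli's theorem, a product
of two operators is given by (\ref{def}) on the space of chains
$E\dashrightarrow E'\dashrightarrow E''$, with the product of the two pairings.
For $x\neq y$ neither this space nor the pairing depends on the order of the
modifications.

Let $x=y$. The chains of total type $\lambda+\mu$ form a dense open substack
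isomorphic to $Z_{\lambda+\mu}$. In a suitable trivialization such a chain is
$1,\tau^\lambda,\tau^{\lambda+\mu}$. Then $\cT_p$ and $\cT_{p'}$ for the total
modification have dual bases made of root vectors times powers of $\tau$. These
bases are the unions of the corresponding bases for the two steps, so the two
densities agree.
\end{pf}

\subsection{Parameterization of the modifications}

Until Section 5 we take $G=PGL_n$. For $t\neq0$ let
\[
W_t=\{(\psi_i)_{i\in\ZZ}\;:\;\psi_{i+n}=t\psi_i\}.
\]
These spaces form a vector bundle of rank $n$ on $\PP^1\setminus\{0,\infty\}$.
Let $b_l$ be the section supported on $l+n\ZZ$ and equal to $1$ at the site
$l$, so that $b_{l-n}=tb_l$. Let $L^0_l$ be the lattice at $0$ spanned by the
$b_i$ with $i\leq l$, and $L^\infty_l$ the lattice at $\infty$ spanned by the
$b_i$ with $i\geq l$. Extending the bundle by $L^0_n$ and $L^\infty_{1-d}$ we
get a bundle $E^{(d)}$ of degree $d$ on $\PP^1$. The two chains of lattices
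give it complete flags at $0$ and $\infty$.

A flag-preserving map $C:E^{(d)}\to E^{(d+k)}$ sends $b_l$ to a combination of
$b_{l-k},\ldots,b_l$. So it is a periodic difference operator
\begin{equation}\label{C}
(C\psi)_i=\sum_{j=0}^kc_{i,j}\psi_{i+j},\qquad c_{i+n,j}=c_{i,j}.
\end{equation}
It is invertible at $0$ and $\infty$ exactly when all $c_{i,0}$ and $c_{i,k}$
are non-zero. We write $C(t)$ for its action on $W_t$.

Let $\cR$ be the stack of $PGL_n$-bundles with complete flags at $0$ and
$\infty$ and a line at $1$. It is smooth, with one irreducible component for
each degree $d\in\ZZ/n$. Let $\one\in W_1$ be the constant sequence, and put
$o_d=(E^{(d)},F\one)\in\cR$. By (\ref{C}) with $k=0$, the only endomorphisms of
$o_d$ are scalars. The sheaf of endomorphisms preserving the flags and the line
has Euler characteristic $n^2-n(n-1)-(n-1)=1$, so its first cohomology
vanishes. Thus $o_d$ is an open dense point of its component, and it has no
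automorphisms.

The fibre of the forgetful map $\Bun\to\cR$ over $o_d$ is the product of flag
varieties
\[
Y=\Fl(W_1/F\one)\times\prod_{r=2}^m\Fl(W_{t_r}).
\]
Hence $\cH=\bigoplus_{d\in\ZZ/n}\cH_d$ with $\cH_d=L^2(Y)$. The group
\[
\cG=\Big\{(g_1,\ldots,g_m)\in\prod_{r=1}^mGL(W_{t_r})\;:\;g_1\one=\one\Big\}
\]
acts on $Y$, and the operators $g^*$, $g\in\cG(F)$, are unitary on $L^2(Y)$.

Fix $1\leq k\leq n-1$. A modification of type $\omega_k$ is an inclusion
$E\subset E'$ whose quotient has length $k$ and is killed by $\tau$. It is
determined by $S=\ker(E_x\to E'_x)$. So the modifications $E'_S$ of $o_d$ are
indexed by the points $S$ of $\Gr=\Gr(k,W_x)$.

Choose a basis $\psi^1,\ldots,\psi^k$ of $S$, and let
$v_i=(\psi^1_i,\ldots,\psi^k_i)$. Put
\[
\Delta_i(S)=\det(v_i,\ldots,v_{i+k-1}),\qquad
\Theta(S)=\prod_{i=1}^n\Delta_i(S),\qquad
(\nabla\psi)_i=\psi_{i+1}-\psi_i .
\]
The operator $\nabla$ is invertible on $W_x$ because $x\neq1$. Let
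$\Delta_{i,j}$ be the determinant of $v_i,\ldots,v_{i+k}$ with $v_{i+j}$
omitted. Then $\Delta_{i,0}=\Delta_{i+1}(S)$, $\Delta_{i,k}=\Delta_i(S)$, and
\begin{equation}\label{expand}
\Delta_i(\nabla S)=\sum_{j=0}^k(-1)^j\Delta_{i,j}.
\end{equation}
Let $\Gr^\circ\subset\Gr$ be the open set where
$\Theta(S)\Theta(\nabla S)\neq0$.

\begin{prop}\label{param}
Over any extension of $F$, one has $E'_S\simeq o_{d+k}$ if and only if
$S\in\Gr^\circ$. In that case the inclusion $E^{(d)}\subset E'_S$ is the
operator $C_S$ with coefficients
\begin{equation}\label{CS}
c_{i,j}=(-1)^j\Delta_{i,j}/\Delta_i(\nabla S).
\end{equation}
It satisfies $C_S\one=\one$, and $\det C_S(t)$ is a non-zero multiple of
$(t-x)^k$.
\end{prop}

\begin{pf}
Let $S\in\Gr^\circ$. The coefficients (\ref{CS}) are periodic, and the extreme
ones are non-zero. Cramer's rule gives $C_SS=0$, and (\ref{expand}) gives
$C_S\one=\one$. The determinant of $C_S:E^{(d)}\to E^{(d+k)}$ has $k$ zeros.
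They all lie at $x$, since the kernel there has dimension at least $k$. So
$C_S$ identifies $E'_S$ with $o_{d+k}$.

Conversely, an isomorphism $E'_S\simeq o_{d+k}$ gives an operator (\ref{C})
which kills $S$, has non-zero extreme coefficients, and sends $\one$ to a
non-zero multiple of $\one$. If $\psi\in S$ vanishes at $k$ consecutive sites,
the recurrence $C\psi=0$ gives $\psi=0$. Hence $\Theta(S)\neq0$. If
$\nabla\psi$ vanishes at $i,\ldots,i+k-1$, then $\psi_i=\cdots=\psi_{i+k}$ and
$0=(C\psi)_i=\psi_i(C\one)_i$. Again $\psi=0$, so $\Theta(\nabla S)\neq0$.
\end{pf}

\section{Integral representation of the Hecke operators}

\subsection{Hecke operators as averages of unitary operators}

For $S\in\Gr^\circ$ put $g_S=(C_S(t_1),\ldots,C_S(t_m))\in\cG$. Both
$\Theta(S)$ and $\Theta(\nabla S)$ are sections of
$\mathcal{O}(n)\simeq K_{\Gr}^{-1}$. They define the densities
\[
\alpha=\frac{|dS|}{|\Theta(S)|},\qquad
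\alpha'=\frac{|dS|}{|\Theta(\nabla S)|},\qquad
\nu=(\alpha\alpha')^{1/2}.
\]

\begin{prop}\label{average}
There is a constant $c_k(x)>0$ such that
$H_{\omega_k,x}:\cH_{d+k}\to\cH_d$ is given by
\[
H_{\omega_k,x}f=c_k(x)\int_{\Gr^\circ(F)}g_S^*f\,d\nu(S).
\]
\end{prop}

\begin{pf}
Let $Z_\cR$ be the Hecke correspondence for $\cR$. Then $Z$ is the pull-back of
$Z_\cR$ to $\Bun$ along either projection, and the pairing (\ref{pair}) comes
from $Z_\cR$. The Grassmannian $\Gr=p^{-1}(o_d)$ is open in $Z_\cR$. On it
$\cT_p=\cT\Gr$, so (\ref{pair}) identifies $\cT_{p'}$ with $\cT^*\Gr$. The
natural map $\cT_{p'}\to\cT Z_\cR$ becomes a map of vector bundles
\[
\pi:\cT^*\Gr\longrightarrow\cT\Gr,
\]
defined on the whole Grassmannian.

Since $p'$ is smooth, the cokernel of $\pi$ at $S$ is the space of
infinitesimal deformations of $E'_S$ in $\cR$. It vanishes exactly when $E'_S$
is an open point, that is, when $E'_S\simeq o_{d+k}$. By Proposition
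\ref{param}, the section $\det\pi$ of $K_{\Gr}^{-2}\simeq\mathcal{O}(2n)$
vanishes exactly on the $2n$ hyperplane sections $\Delta_i(S)=0$ and
$\Delta_i(\nabla S)=0$.

These are Schubert divisors, hence irreducible. The divisors of each family are
distinct. The two families have no common member, because (\ref{expand})
involves $k+1\geq2$ different Pl\"ucker coordinates. Comparing degrees we get
\begin{equation}\label{detpi}
\det\pi=\mathrm{const}\cdot\Theta(S)\Theta(\nabla S).
\end{equation}
The constant is non-zero. It does not depend on $d$, since a change of $d$ only
relabels the lattices at $\infty$.

The part of $Z$ with $\deg E=d$ contains $Y\times\Gr^\circ$ as a dense open
subset, with $p(y,S)=y$ and $p'(y,S)=g_Sy$. The projection of $\cT_{p'}$ to
$\cT\Gr$ is $\pi$. So in (\ref{def}) we may take $\eta'=g_{S*}\eta$ and
$\sigma'=\pi^{-1}\sigma$. The integrand becomes
$(g_S^*f)\,\bar h\,|\det\pi|^{-1/2}$, and (\ref{detpi}) finishes the proof.
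\end{pf}

\subsection{The measure in Givental variables}

On the chart $\Delta_1\neq0$ choose the basis of $S$ so that $v_1,\ldots,v_k$
is the standard basis of $F^k$. Define a $k\times(n-k)$ matrix $M$ by
\[
v_{k+b}=\sum_{a=1}^kM_{ab}\,v_{k+1-a},\qquad b=1,\ldots,n-k.
\]
Then $|dS|=\prod|dM_{ab}|$. Let $D_{ab}$ be the determinant of the largest
square block of $M$ with consecutive rows and columns and lower right corner
$(a,b)$. Put $D_{a0}=D_{0b}=1$ and
\begin{equation}\label{w}
w_{ab}=D_{ab}/D_{a-1,b-1}.
\end{equation}
These are the pivots of the factorization of $M$ into two-diagonal matrices
(see \cite{GP}, \cite{BFZ}). They are the Grassmannian counterparts of the
variables $e^{T_{k,i}}$ of \cite{GKLO}, with the diagonals of $M$ in place of
the rows of Givental's array.

\begin{lem}\label{haar}
The map $M\mapsto w$ is birational. Up to a sign and a power of $x$, one has
$\Theta(S)=\prod w_{ab}$. The density $\alpha$ is a constant multiple of
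$\prod d^\times w_{ab}$.
\end{lem}

\begin{pf}
By the Schur complement formula, $w_{ab}-M_{ab}$ is a rational function of the
entries $M_{a'b'}$ with $a'\leq a$, $b'\leq b$ and $(a',b')\neq(a,b)$. So the
change of variables is triangular, with Jacobian one. Up to signs and powers of
$x$, the minors $\Delta_2,\ldots,\Delta_n$ are
\[
D_{k,1},\ldots,D_{k,n-k},\ D_{k-1,n-k},\ldots,D_{1,n-k}.
\]
Each is the product of the $w_{ab}$ along one diagonal, and each diagonal
occurs once.
\end{pf}

Let $T=(T_{ab})$ be a real array. For a polynomial $P=\sum P_\mu w^\mu$ put
\[
\deg_TP=\max\{\langle\mu,T\rangle:\ P_\mu\neq0\},
\]
and extend this to rational functions by $\deg_T(P/Q)=\deg_TP-\deg_TQ$. Then
$-\deg_T$ is a valuation of $F(w)$ which is trivial on $F$. Consider the
function
\[
R=\frac{\Theta(\nabla S)}{\Theta(S)}
=\prod_{i=1}^n\sum_{j=0}^k(-1)^j\frac{\Delta_{i,j}}{\Delta_i}\,.
\]
The ratios $\Delta_{i,k-1}/\Delta_i$ are the terms of the Givental type
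potential of the Grassmannian \cite{MR}. The next lemma says that $R$ grows in
every direction. The analogous property of the potential is what makes
Givental's integral converge (cf.\ \cite{Ri}).

\begin{lem}\label{growth}
If $T\neq0$, then $\deg_TR>0$.
\end{lem}

\begin{pf}
The torus which rescales $v_1,\ldots,v_n$ acts on each $w_{ab}$ by a character.
For fixed $i$ it acts on $\Delta_{i,0},\ldots,\Delta_{i,k}$ by distinct
characters, because $i,\ldots,i+k$ are distinct modulo $n$. Write these
functions over a common denominator which is an eigenvector of the torus. Their
numerators then have no monomial in common, so there is no cancellation in
(\ref{expand}). Hence
\[
\deg_TR=\sum_{i=1}^n\ \max_{0\leq j\leq k}\deg_T(\Delta_{i,j}/\Delta_i).
\]
Each summand is non-negative, as one sees by taking $j=k$.

Suppose that $\deg_TR=0$. Then $\deg_T(\Delta_{i,j}/\Delta_i)\leq0$ for all
$i,j$. For $j=0$ this reads $\deg_T\Delta_{i+1}\leq\deg_T\Delta_i$. Since
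$\Delta_1=1$ and $\Delta_{n+1}=x^k$, all $\Delta_i$ have degree zero. By Lemma
\ref{haar},
\begin{equation}\label{sumT}
\sum_{a,b}T_{ab}=0.
\end{equation}
Next, Cramer's rule gives the recursion
\[
v_{i+k}=\sum_{j=0}^{k-1}\pm\frac{\Delta_{i,j}}{\Delta_i}\,v_{i+j}.
\]
By induction on $b$ it follows that $\deg_TM_{ab}\leq0$ for all $a,b$. But
$M_{ab}$ is $w_{ab}$ plus a rational function of the other variables, so
$\deg_TM_{ab}\geq T_{ab}$. Thus all $T_{ab}\leq0$, and (\ref{sumT}) forces
$T=0$.
\end{pf}

\begin{lem}\label{box}
Let $R\neq0$ be a rational function of $w_1,\ldots,w_q$ over $F$ such that
$\deg_TR>0$ for all real $T\neq0$. Then
$\int|R|^{-\delta}\prod d^\times w_j<\infty$ for all sufficiently small
$\delta>0$.
\end{lem}

This is proved in Appendix A. We need the exponent $1/2$ rather than a small
one. It is reached by a duality which exchanges $\alpha$ and $\alpha'$.

\begin{te}\label{finite}
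The measure $\nu$ is finite. For every $\lambda$ and all $f,h\in\cH$ the
integral (\ref{def}) converges absolutely. The $H_{\lambda,x}$ are commuting
bounded normal operators, and $H_{\lambda,x}^*=H_{\lambda^*,x}$.
\end{te}

\begin{pf}
We have $\nu=|R|^{-1/2}\alpha=|R|^{1/2}\alpha'$. Using the first expression
where $|R|\geq1$ and the second where $|R|\leq1$, we get
\begin{equation}\label{split}
\nu\leq|R|^{-\delta}\alpha+|R|^{\delta}\alpha',\qquad0<\delta\leq1/2.
\end{equation}
For small $\delta$ the first term has finite mass, by Lemmas \ref{haar},
\ref{growth} and \ref{box}.

For the second term, equip $W_x$ with the non-degenerate symmetric form
$\sum_{i\bmod n}\psi_i\chi_{-i}$. The operator $\nabla$ is self-adjoint for
this form. So the subspace $\tilde S=(\nabla S)^\perp\in\Gr(n-k,W_x)$ satisfies
$\nabla\tilde S=S^\perp$. The cyclically consecutive minors of a subspace and
of its orthogonal complement agree up to order and constant factors. Hence, up
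to constants, the isomorphism $S\mapsto\tilde S$ takes $\alpha'$ to $\alpha$
and $R$ to $1/R$. The second term of (\ref{split}) thus becomes the first term
for $\Gr(n-k,W_x)$, and $\nu$ is finite.

By Proposition \ref{average}, $\|H_{\omega_k,x}\|\leq c_k(x)\,\nu(\Gr(F))$.
Every dominant coweight is a sum of fundamental ones, so the remaining
statements follow from Lemma \ref{formal}.
\end{pf}

\subsection{Connection with the Baxter operator}

Let $k=1$ and $S=F\psi$. Put $u_i=\psi_{i+1}/\psi_i$, so that
$u_1\cdots u_n=x$. Then
\begin{equation}\label{k1}
(C_S\chi)_i=\frac{\chi_{i+1}-u_i\chi_i}{1-u_i},\qquad
\nu=\mathrm{const}\cdot\prod_{i=1}^n|1-u_i|^{-1/2}\prod_{i=1}^{n-1}d^\times u_i.
\end{equation}
Thus $C_S$ is a periodic version of the two-diagonal blocks of \cite{GKLO}. The
weight is a product over the links of a closed chain, as in the Baxter operator
of the periodic Toda chain \cite{PG}. For $n=2$ and $s=u_1$ we recover the
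measure $|s(s-1)(s-x)|^{-1/2}|ds|$ of \cite{EFK2}.

\section{Iteration of the Hecke operators}

\subsection{Compactness}

By Proposition \ref{average}, $H_{\omega_k,x}^N$ is the average of $g^*$
against the image of $c_k(x)^N\nu^{\otimes N}$ under the map
\[
\Phi_N:(\Gr^\circ)^N\to\cG,\qquad
(S_1,\ldots,S_N)\mapsto g_{S_N}\cdots g_{S_1}.
\]
Let $\cG_1\subset\cG$ be the subgroup defined by $\det g_1=\cdots=\det g_m$. It
is smooth of codimension $m-1$, and $\cG_1(F)$ acts transitively on the compact
space $Y(F)$. By Proposition \ref{param}, the image of $\Phi_N$ lies in the
coset of $\cG_1$ on which $(t_r-x)^{-Nk}\det g_r$ is independent of $r$.

\begin{prop}\label{subm}
For large $N$ the map $\Phi_N$ to this coset is smooth on a dense open subset.
\end{prop}

The proof is in Appendix B.

The $F$-points of a proper closed subvariety have measure zero, and the
preimage of a null set under a submersion is a null set. Hence the image of
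$\nu^{\otimes N}$ is absolutely continuous on the coset. By Theorem
\ref{finite} its density is integrable. So, up to a unitary factor, each block
of $H_{\omega_k,x}^N$ has the form
\begin{equation}\label{conv}
\int_{\cG_1(F)}\phi(g)\,g^*\,dg,\qquad\phi\in L^1(\cG_1(F)).
\end{equation}
If $\phi$ is continuous with compact support, (\ref{conv}) has a continuous
kernel on the compact homogeneous space $Y(F)$, and is therefore compact. Such
$\phi$ are dense in $L^1$, and the norm of (\ref{conv}) is at most
$\|\phi\|_{L^1}$. Thus $H_{\omega_k,x}^N$ is compact.

A normal operator with a compact power is compact. So the $H_{\omega_k,x}$ are
compact, and so are their products $H_{\lambda,x}$, $\lambda\neq0$. This proves
(a).

\subsection{The common kernel}

\begin{prop}\label{kernel}
If $H_{\omega_1,x}f=0$ for all unmarked $x$, then $f=0$.
\end{prop}

\begin{pf}
We may assume that $f$ lies in one of the spaces $\cH_d$. Write $g_u$ for the
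element of $\cG(F)$ given by (\ref{k1}). By assumption, the integral of
$g_u^*f\prod|1-u_i|^{-1/2}$ over $u_1\cdots u_n=x$ vanishes for all but
finitely many $x$. Multiply it by $|x|^\kappa$, where $0<\kappa\leq1/4$, and
integrate against $d^\times x$. We get
\[
\int_{F^n}g_u^*f\,\prod_{i=1}^nd\mu_\kappa(u_i)=0,\qquad
d\mu_\kappa(u)=|u|^\kappa|1-u|^{-1/2}d^\times u.
\]
The measure $\mu_\kappa$ is finite, which justifies the use of Fubini's
theorem. As $\kappa\to0$ its mass tends to infinity, while its mass outside any
fixed neighbourhood of $0$ stays bounded. So the normalized product measures
concentrate at $u=0$.

The map $u\mapsto g_u$ is continuous at $0$, where $C_S$ becomes the shift
operator, an element $g_0$ of $\cG(F)$. Since $\|g_u^*f\|=\|f\|$, we may pass
to the limit and obtain $g_0^*f=0$. Hence $f=0$.
\end{pf}

This proves (b). The last statement of Theorem \ref{T1} is the spectral theorem
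for a commuting family of compact normal operators with zero common kernel.

\section{On a generalization to other groups}

We now prove Theorem \ref{T2}, under its assumptions on $F$ and $G$.

\subsection{A rigid moduli problem}

Let $\theta$ be the Chevalley involution of $G$, and $\rho^\vee$ the half-sum
of the positive coroots. Since $-1$ lies in the Weyl group, $\theta$ is
conjugate over $\CC$ to $\operatorname{Ad}\rho^\vee(-1)$ (see \cite{Yu}). Its
fixed subalgebra has dimension $n_+$, the number of positive roots.

Let $\mathbf{P}$ be the standard parahoric subgroup conjugate to that of the
point $\rho^\vee/2$ of the apartment. Following \cite{Yu}, we now take for
$\cR$ the stack of $G$-bundles with a Borel reduction at $0$ and
$\mathbf{P}$-level structures at $1$ and $\infty$. As $\mathbf{P}$ contains the
Iwahori subgroup, there is a surjective forgetful map $\Bun\to\cR$.

The stack $\cR$ is smooth, is defined over $\mathbb{Q}$, and has dimension
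\[
-\dim G+n_++2\cdot\tfrac12(\dim G-n_+)=0.
\]
So its tangent complex is locally a map of vector bundles of equal rank. The
determinant of this map is a section $\vartheta$ of $K_\cR^{-1}$. It vanishes
exactly at the points which have infinitesimal automorphisms. A point with
$\vartheta\neq0$ is open, so each component has at most one such geometric
point.

For each affine simple root $i$, enlarging the Iwahori subgroup at $0$ to the
$i$-th minimal parahoric subgroup gives a $\PP^1$-bundle $\cR\to\cR_i$. On its
fibres $K_\cR^{-1}$ has degree two, so $\vartheta$ restricts to a binary
quadratic form.

\begin{lem}\label{roots}
Over $\CC$, each component of $\cR$ contains a point $o$ with
$\vartheta(o)\neq0$. On the fibre of $\cR\to\cR_i$ through $o$ the form
$\vartheta$ has two distinct roots.
\end{lem}

\begin{pf}
The double cover $t=4z/(1+z)^2$ is branched over $1$ and $\infty$, and its
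involution is $z\mapsto1/z$. Lift this involution to the trivial $G$-bundle by
means of $\theta\in G(\CC)$. At a ramification point, choose a local coordinate
$\zeta$ on which the involution acts by $-1$, and conjugate $\theta$ to
$\rho^\vee(-1)$. The gauge transformation $\rho^\vee(\zeta)^{-1}$ takes the
invariant $\fg$-valued functions to the parahoric subalgebra of $\rho^\vee/2$.
So the equivariant bundle, with the standard Borel subgroup at $z=0$, descends
to a point $o\in\cR(\CC)$.

Put $(\hat\theta\xi)(z)=\theta\xi(1/z)$ for $\xi\in\fg[z,z^{-1}]$. This
involution is $-1$ on the Cartan subalgebra $\mathfrak{t}$ and exchanges
opposite affine root spaces. The infinitesimal automorphisms of $o$ are the
$\hat\theta$-invariant elements of the Iwahori subalgebra. They lie in
$\mathfrak{t}^\theta=0$, so $\vartheta(o)\neq0$.

In the $i$-th minimal parahoric subalgebra the invariants are spanned by
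$X_i+\hat\theta X_i$, where $X_i$ is a simple root vector. This is a non-zero
semisimple element of the $i$-th copy of $\mathfrak{sl}_2$. It has exactly two
fixed points on the fibre $\PP^1$, and these are the zeros of $\vartheta$.

Finally, the normalizer of the Iwahori subgroup at $0$ acts on $\cR$. It
permutes the components transitively and permutes the affine simple roots.
\end{pf}

\begin{lem}\label{klt}
The pair $(\cR,\frac12\operatorname{div}\vartheta)$ is Kawamata log terminal
(klt).
\end{lem}

\begin{pf}
We work over $\CC$. With our normalization of $|\cdot|$, the claim is that
$|\vartheta|^{-1/2}$ is locally integrable on smooth charts of $\cR$ (see
\cite{Kol}). Fix a point $o$ as in Lemma \ref{roots} and a sequence
$i_1,i_2,\ldots$ of affine simple roots. Define the Bott--Samelson varieties
\[
B_0=\{o\},\qquad B_j=B_{j-1}\times_{\cR_{i_j}}\cR.
\]
Each $B_j$ is a $\PP^1$-bundle over $B_{j-1}$. It has a section on which the
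map to $\cR$ restricts to that of $B_{j-1}$. Since $B_0\to\cR$ is \'etale, all
the maps $B_j\to\cR$ are smooth.

These charts cover the component of $o$. Indeed, any two points of $\Bun(\CC)$
are isomorphic away from $0$, because $G$-bundles on the affine line are
trivial and $G(\CC[t^{-1}])$ acts transitively on the flags at the other marked
points. Also, the Bott--Samelson varieties cover the neutral component of the
affine flag variety.

Choose smooth metrics on the projective varieties $B_j$ and on the line bundles
involved. We show by induction that $|\vartheta|^{-1/2}\in L^q(B_j)$ for some
$q>1$ depending on $j$. For a binary quadratic form $Q$ and $0<\epsilon<1/2$,
\begin{equation}\label{quad}
\int_{\PP^1(\CC)}|Q|^{-1/2-\epsilon}\leq
C_\epsilon\,\|Q\|^{-1/2+\epsilon}\,|\operatorname{disc}Q|^{-\epsilon},
\end{equation}
where $\|Q\|$ is the largest modulus of a coefficient. This follows from
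homogeneity in $Q$ and the identity
$\int_\CC|z(z-a)|^{-1/2-\epsilon}|dz|=C'_\epsilon|a|^{-2\epsilon}$.

Apply (\ref{quad}) to $\vartheta$ on the fibres of $B_j\to B_{j-1}$. The norm
$\|Q\|$ is bounded above, and it is at least a constant times the value of
$|\vartheta|$ on the section. Hence
\[
\int_{B_j}|\vartheta|^{-1/2-\epsilon}\leq
C\int_{B_{j-1}}|\vartheta|^{-1/2}\,|\operatorname{disc}Q|^{-\epsilon}.
\]
The generic point of $B_{j-1}$ maps to $o$. By Lemma \ref{roots},
$\operatorname{disc}Q$ is therefore a non-zero section of a line bundle, and a
small negative power of its modulus is integrable. H\"older's inequality and
the induction hypothesis show that the right side is finite for small
$\epsilon$.
\end{pf}

\subsection{Proof of Theorem \ref{T2}}

Let $L$ be the reductive quotient of $\mathbf{P}$. We now put
$\cG=L\times L\times G^{m-1}$, and let $Y$ be the flag variety of $\cG$. Let
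$\cM\to\cR$ be the $\cG$-torsor of trivializations of the $L$-bundles at
$1,\infty$ and of the fibres at $t_2,\ldots,t_m$. Then $\Bun$ is the quotient
of $\cM$ by a split Borel subgroup of $\cG$.

A point of $\cR$ with $\vartheta\neq0$ has a finite automorphism group. The
first Galois cohomology of a finite group over $F$ is finite, so there are
finitely many such $F$-points up to isomorphism. Consider those points $o$
among them which lift to $\Bun(F)$. For each of these the torsor $\cM_o$
reduces to a split Borel subgroup and is therefore trivial. We fix a
trivialization.

The fibres of $\Bun\to\cR$ over these points are copies of $Y$. On $F$-points
they cover $\Bun(F)$ up to a null set, each with a constant finite
multiplicity. So pull-back, suitably normalized, embeds $\cH$ in
$\bigoplus_oL^2(Y)$.

Let $\Gr^\lambda(o)$ be the variety of modifications of $o$ of type $\lambda$.
Let $U_{oo'}$ be the variety of such modifications together with an isomorphism
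of the result with $o'$. It is empty or finite \'etale over the open set
$p'^*\vartheta\neq0$ of $\Gr^\lambda(o)$. A point $s\in U_{oo'}$ identifies
$\cM_o$ with $\cM_{o'}$, and so gives an element $g_s\in\cG$. The computation
at the end of the proof of Proposition \ref{average} shows that $H_{\lambda,x}$
is the compression to $\cH$ of a finite matrix with entries
\begin{equation}\label{blocks}
\mathrm{const}\cdot\int_{U_{oo'}(F)}g_s^*\,d\nu(s),\qquad
\nu=|\det\pi|^{-1/2}.
\end{equation}
As before, $\pi:\cT_{p'}\to\cT\Gr^\lambda(o)$ represents the pull-back of the
tangent complex of $\cR$. So the divisor of $\det\pi$ is
$p'^*\operatorname{div}\vartheta$.

We claim that $\nu$ is finite. The closure $\overline{\Gr}{}^\lambda$ is a
normal projective Gorenstein variety with rational, hence canonical,
singularities, and its boundary has codimension at least two (\cite{Fa},
\cite{KWWY}). The variety $\overline{\Gr}{}^\lambda(o)$ is \'etale over the
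closed Hecke correspondence $\overline{Z}_\cR$. Locally in the smooth topology,
$p':\overline{Z}_\cR\to\cR$ is a product with fibre
$\overline{\Gr}{}^{\lambda^*}$. By Lemma \ref{klt}, the pair
\[
\big(\overline{\Gr}{}^\lambda(o),\ \tfrac12\,p'^*\operatorname{div}\vartheta\big)
\]
is klt. Take a log resolution of it over $F$. There the rational section
$(\det\pi)^{-1}$ of $K^2$ has at most simple poles, along a normal crossings
divisor. The square root of its modulus is thus integrable on the compact set
of $F$-points, which proves the claim.

It follows that $H_{\lambda,x}$ is bounded, and Lemma \ref{formal} gives
commutativity, normality and the formula for the adjoint. Now let
$\lambda\neq0$ and apply (\ref{blocks}) to $H_{\lambda,x}^N=H_{N\lambda,x}$.
Appendix B shows that for large $N$ the map $s\mapsto g_s$ is smooth on a dense
open subset of $U_{oo'}$. So the entries (\ref{blocks}) have the form
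(\ref{conv}) for the group $\cG(F)$, and are compact. Since $H_{\lambda,x}$ is
normal, it is compact. \hfill$\square$

\section{Conclusions}

We have proved the compactness conjecture for $PGL_n$ in genus zero. The main
estimate is the convergence of the integral (\ref{main}), which Givental
variables reduce to the piecewise linear inequality of Lemma \ref{growth}.

The conjecture in full generality is not settled here. For the groups of
Theorem \ref{T2} we have proved (a) but not (b), so the spectrum is shown to be
discrete only on the orthogonal complement of the common kernel. The types
$D_{2l+1}$ with $l\geq2$ and $E_6$ are not covered, because their Chevalley
involution is outer. In positive genus we have no suitable rigid moduli
problem. We have also not addressed the description of the spectrum by real
opers, conjectured in \cite{EFK1} for $F=\CC$.

\appendix

\section{Appendix A}

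Here we prove Lemma \ref{box}. Let $\|P\|$ be the largest modulus of a
coefficient of a polynomial $P$. If $P$ has degree at most $\ell$, if
$\Omega\subset F$ is a ball and if $\delta\ell<1$, then
\begin{equation}\label{remez}
\int_{\Omega^q}|P(u)|^{-\delta}|du|\leq C\,\|P\|^{-\delta},
\end{equation}
with $C$ independent of $P$.

To see this for $q=1$, factor $P$ over an algebraic closure of $F$. On $\Omega$
we have $|P(u)|\geq c\|P\|\prod|u-a_j|$, where the product is over the roots in
a fixed large ball. The integral of $|u-a|^{-\delta\ell}$ over $\Omega$ is
bounded uniformly in $a$, as one sees by replacing $a$ with a nearest point of
$F$. H\"older's inequality then gives (\ref{remez}). For $q>1$, regard $P$ as a
polynomial in $u_q$, and let $P_1$ be a coefficient of it with
$\|P_1\|=\|P\|$. The integral over $u_q$ is at most
$C|P_1(u_1,\ldots,u_{q-1})|^{-\delta}$, and we conclude by induction.

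Now write $R=P/Q$. The function $T\mapsto\deg_TR$ is continuous and positively
homogeneous, so $\deg_TR\geq c\|T\|$ for some $c>0$. Fix $\varpi\in F$ with
$|\varpi|>1$. The torus $(F^\times)^q$ is the disjoint union of the boxes
\[
w_j=\varpi^{T_j}u_j,\qquad 1\leq|u_j|<|\varpi|,\qquad T\in\ZZ^q.
\]
On such a box $|Q|\leq C|\varpi|^{\deg_TQ}$. As a polynomial in $u$, $P$ has
norm at least $c'|\varpi|^{\deg_TP}$. By (\ref{remez}), the box contributes at
most
\[
C|\varpi|^{-\delta\deg_TR}\leq C|\varpi|^{-\delta c\|T\|},
\]
which is summable over $T$. \hfill$\square$

\section{Appendix B}

Here we prove Proposition \ref{subm} and its analogue used in Section 5.2. Let
$\fg$ be $\mathfrak{gl}_n$ in the first case and the Lie algebra of $G$ in the
second. We may assume that $F$ is replaced by its algebraic closure.

Let $\cM$ be a stack of bundles with level structures at the marked points. By
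Serre duality, its cotangent space at $E$ is a finite-dimensional space $V_E$
of rational one-forms with values in $\ad E$. These forms are regular at the
unmarked points and satisfy conditions at the marked points which depend only
on the level structure.

Fix $E$, and consider the map $\Gr^\lambda\to\cM$ which sends a modification to
its result $E'$. The image of a tangent vector $\xi\in\fg_E$ pairs with
$\varphi\in V_{E'}$ as $\Res_x(\xi,\varphi)$. This vanishes for all $\xi$
exactly when $\varphi$ is also regular at $x$ as a form with values in $\ad E$.
So the cokernel of the differential is dual to $V_E\cap V_{E'}$.

\begin{lem}\label{higgs}
Let $\lambda$ be non-central. For large $N$ and a generic modification $E'$ of
type $N\lambda$, every element of $V_E\cap V_{E'}$ takes values in the centre
of $\fg$.
\end{lem}

\begin{pf}
The condition is open and $\Gr^{N\lambda}$ is irreducible, so it suffices to
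find one such $E'$. Trivialize $E$ on a Zariski neighbourhood of $x$. The field
$F((\tau))$ has infinite transcendence degree over $F(t)$. Using coordinates on
the big cell, we can therefore choose an $F[[\tau]]$-point $\gamma$ of the
structure group which lies on no proper subvariety defined over $F(t)$.

Let $E_N$ be the modification given by $\gamma\tau^{N\lambda}$. A form
$\varphi\in V_E$ belongs to $V_{E_N}$ exactly when
$\operatorname{Ad}(\gamma^{-1})\varphi$ lies, modulo $\tau^N$ and higher powers
prescribed by $N\lambda$, in the proper parabolic subalgebra $\mathfrak{p}$
defined by $\lambda$. More precisely, its component in each root space
$\fg_\beta\not\subset\mathfrak{p}$ must vanish to order
$N|\langle\beta,\lambda\rangle|$.

The finite-dimensional spaces $V_E\cap V_{E_N}$ thus decrease with $N$ and
stabilize. For $\varphi$ in the stable space,
$\operatorname{Ad}(\gamma^{-1})\varphi$ takes values in $\mathfrak{p}$. This is
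an algebraic condition on $\gamma$ defined over $F(t)$, so it holds for every
element of the group. Hence $\varphi$ takes values in the intersection of all
conjugates of $\mathfrak{p}$, which is the centre of $\fg$.
\end{pf}

In the setting of Section 5.2 the centre is zero. So $\Gr^{N\lambda}(o)\to\cM$
is generically smooth. The maps $U_{oo'}\to\Gr^{N\lambda}(o)$ and
$\cG=\cM_{o'}\to\cM$ are \'etale. Hence $s\mapsto g_s$ is smooth on a dense
open subset of $U_{oo'}$.

For Proposition \ref{subm}, let $\cM$ be the stack of vector bundles with flags
at $0,\infty$ and isomorphisms $W_{t_r}\to E_{t_r}$, $r=1,\ldots,m$. The image
of $\one$ defines a line at $1$, and so a map $\cM\to\cR$. A bundle of degree
$d$ lying over $o_d$ has a unique flag-preserving isomorphism with $E^{(d)}$
which takes the image of $\one$ to $\one$. This identifies an open substack of
$\cM$ with $\cG$.

The variety $(\Gr^\circ)^N$ is an open subset of the variety of chains of $N$
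modifications of type $\omega_k$, so it is birational to $\Gr^{N\omega_k}$.
Under these identifications the map $\Gr^{N\omega_k}\to\cM$ is $\Phi_N$.

The residues of an element of $V_E$ at $0$ and $\infty$ are nilpotent. So the
central elements of $V_E$ are the scalar one-forms with at most simple poles at
$t_1,\ldots,t_m$ and no other poles. They form a space of dimension $m-1$. By
Lemma \ref{higgs}, the differential of $\Phi_N$ has generic rank
$\dim\cG-(m-1)=\dim\cG_1$ for large $N$. This proves Proposition \ref{subm}.
\hfill$\square$

\end{document}
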